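\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{untheorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title[Collapsed and confined lattice polymers]{Knotting and smooth growth of collapsed and confined lattice polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider self-avoiding walks and polygons that attract themselves or are packed into a cube. These are the standard lattice models of a polymer in a poor solvent and of a polymer in a container.

We prove the Frisch--Wasserman--Delbr\"uck conjecture for these polygons at every positive temperature and every packing fraction below one: with exponentially high probability they have linearly many summands of any given knot type. We also prove that the free energy of the self-attracting self-avoiding walk exists and equals that of polygons, in every dimension $d\ge2$ and for every strength of attraction. The knotting result follows from a pattern theorem, proved by counting attachments as Chapman did for knot diagrams. Both results depend on a surgery that opens a cavity in a polygon, however densely it is packed.
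\end{abstract}
\maketitle

\section{Introduction}

Lattice polymers are studied in many ensembles: free in space \cite{Ham,Kes}, held in slabs and tubes \cite{Sot,TJOW94}, weighted by a self-attraction \cite{dH,JvR,TJOW96}, or packed into a cube \cite{JOT,LBG}. This paper concerns the last two. In both, the chain can fill a region at positive density.

Long ring polymers are expected to be knotted, and simulations show that dense ones knot especially readily \cite{LBG,OW}. For free polygons without interaction, knotting was proved by Sumners and Whittington \cite{SW} and by Pippenger \cite{Pip}. The standard proof rests on Kesten's pattern theorem \cite{Kes}, which uses the submultiplicativity of the number of walks. Attraction destroys the argument for submultiplicativity. Tight confinement selects an exponentially small set of polygons, about which Kesten's theorem says nothing. To our knowledge, the knotting problem has remained open in both ensembles. For self-attracting walks, even the existence of the free energy has been open \cite{HH,PT,TJOW96}.

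Chapman \cite{Cha}, building on Bender, Gao and Richmond \cite{BGR}, proved that random knot diagrams are knotted by a route that needs no submultiplicativity. Suppose that a pattern can be \emph{attached} at linearly many places in every object of size $n$. There are then about $(n/j)^j$ ways to make $j$ attachments, and making them costs only $e^{O(j)}$. If the class also \emph{grows smoothly}, objects with few copies of the pattern must be exponentially rare. Madras \cite{Mad} used similar counting for lattice clusters. A diagram always has room for an attachment, whereas a lattice polygon may have none. Our main task is to make that room while keeping the polygon in one piece.

After fixing definitions, we state our results beside the earlier ones. We then construct the surgery and use it twice, first as an attachment and then to prove smooth growth. Together these give the pattern theorem, from which knotting follows.

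\section{Definitions}

\subsection{Walks, polygons, and energies}

Fix $d\ge2$. Points of $\Z^d$ are \emph{sites}, and distances are taken in the $\ell^1$ norm $|x|$. We write $B_R(x)$ and $S_R(x)$ for the ball and sphere of radius $R$ about $x$, and omit $x$ when it is the origin. Lattice edges join consecutive spheres. For $R\ge1$ the \emph{shell} $S_R\cup S_{R-1}$ is connected, since a step inward followed by a step outward transfers a unit from one coordinate to any other.

A \emph{polygon} is a cycle in the lattice, and a \emph{walk} is a self-avoiding lattice path starting at the origin. The size $|\omega|$ of either is its number of vertices. Polygons have even size. For a lattice subgraph $\omega$, let $\omega|_A$ be the subgraph of $\omega$ induced on its vertices in $A$.

\begin{definition}
Let $\ell\ge1$, and let $h$ be any real function on the lattice subgraphs of $B_\ell$. The associated \emph{local energy} is
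\[
H(\omega)=\sum_{x\in\omega}h\bigl((\omega-x)|_{B_\ell}\bigr).
\]
The \emph{weight} of $\omega$ is $e^{H(\omega)}$, and the weight of a set is the sum of the weights of its members.
\end{definition}

The principal example is the \emph{contact energy}. It is $\beta$ times the number of lattice edges that are not in $\omega$ but have both endpoints on $\omega$, and it is attractive when $\beta>0$. Bending energies are also local. We fix one local energy throughout. The letter $C$ denotes constants that depend only on $d$ and $H$ and may change from line to line.

Let $W_n$ be the total weight of the walks of size $n$. Let $Z_n$ be that of the polygons of size $n$, counted up to translation. For a finite set $\Lambda$ of sites, let $Z_n(\Lambda)$ be the total weight of the polygons of size $n$ in $\Lambda$. We write $\Lambda_L=\{1,\dots,L\}^d$. A \emph{random walk}, a \emph{random free polygon}, or a \emph{random polygon in $\Lambda_L$} is drawn from the corresponding set with probability proportional to weight.

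\begin{definition}
Two graphs \emph{agree outside} a finite set $A$ of sites if they have the same vertices outside $A$, and the same edges apart from those with both endpoints in $A$.
\end{definition}

If $\omega$ and $\omega'$ agree outside $A$, their energies differ only in terms within distance $\ell$ of $A$. Moreover, $A$ spans at most $d|A|$ lattice edges. Hence, for polygons or for walks,
\begin{equation}\label{eq:local}
|H(\omega)-H(\omega')|\le C|A|,\quad\text{and $\omega'$ and $A$ leave at most $2^{d|A|}$ choices for $\omega$.}
\end{equation}

\subsection{Patterns}

\begin{definition}
A \emph{pattern} is a self-avoiding path $P$ from $-qe_1$ to $qe_1$ in a cube $Q=\{-q,\dots,q\}^d$, where $q\ge1$. It \emph{occurs at $x$} in $\omega$ if $(\omega-x)|_Q=P$.
\end{definition}

Thus no other part of $\omega$ enters the cube of an occurrence.

\subsection{Path systems}

During surgery a polygon is cut into pieces, and we must keep track of how they are connected.

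\begin{definition}
A \emph{path system} is a finite graph on a set of sites whose components are paths, each with at least one edge. Every edge is either a lattice edge or a \emph{jump}, which may join any two distinct sites. Vertices of degree one are \emph{ends}, and the two ends of a component are \emph{mates}.
\end{definition}

Joining an end to an unused site, or to another end that is not its mate, gives a new path system.

\section{Structure theorems for lattice polymers}

\subsection{Knotting and the free energy}

The problem of random knotting goes back to \cite{Del,FW}.

\begin{conjecture}[Frisch--Wasserman, Delbr\"uck]
A random ring polymer is knotted with probability tending to one as its length tends to infinity.
\end{conjecture}

\begin{untheorem}[Sumners--Whittington 1988, Pippenger 1989]
If $d=3$ and $H=0$, a random free polygon of size $n$ is unknotted with probability exponentially small in $n$.
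\end{untheorem}

This was extended to summands of any knot type in \cite{SSW}, and to slabs and tubes of fixed width in \cite{Sot,TJOW94}. We prove the following.

\begin{theorem}\label{thm:knot}
Let $d=3$. Fix a local energy, a nontrivial knot type $K$, and $\varepsilon>0$. There are $c>0$ and $N$ such that the following holds for all even $n\ge N$. With probability at least $1-e^{-cn}$, a random free polygon of size $n$ has at least $cn$ connect summands of type $K$, and in particular is knotted. The same holds for a random polygon of size $n$ in $\Lambda_L$, for every $L$ with $n\le(1-\varepsilon)L^3$.
\end{theorem}

The basic result on the free energy is due to Tesi, Janse van Rensburg, Orlandini and Whittington \cite{TJOW96}.

\begin{untheorem}[Tesi \textit{et al.} 1996]
For the contact energy on $\Z^3$, the limit of $n^{-1}\log Z_n$ over even $n$ exists for every $\beta$. If $\beta\le0$, then $n^{-1}\log W_n$ has the same limit.
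\end{untheorem}

They gave numerical evidence that the second statement persists for $\beta>0$. Existence of the limit for walks has since been proved for sufficiently weak attraction in related models \cite{HH,Uel}, and for prudent walks \cite{PT}. We need no restriction on the interaction.

\begin{theorem}\label{thm:free}
For every $d\ge2$ and every local energy, there is a real number $f$ such that
\[
\lim_{n\to\infty}\frac1n\log W_n=\lim_{\substack{n\to\infty\\ n\text{ even}}}\frac1n\log Z_n=f.
\]
Moreover, $\log W_n\le fn+Cn^{2/(d+1)}\log n$ for all $n\ge2$.
\end{theorem}

The last inequality is an analogue of the Hammersley--Welsh bound \cite{HW}. Theorem~\ref{thm:knot} will be a consequence of the next result.

\begin{theorem}[Pattern Theorem]\label{thm:pattern}
Fix $d\ge2$, a local energy, a pattern $P$, and $\varepsilon>0$. There are $c>0$ and $N$ such that, for $n\ge N$, the probability that $P$ occurs at most $cn$ times is at most $e^{-cn}$ for each of the following:
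\begin{enumerate}
\item a random walk of size $n$;
\item a random free polygon of even size $n$;
\item a random polygon of even size $n$ in $\Lambda_L$, where $n\le(1-\varepsilon)L^d$.
\end{enumerate}
\end{theorem}

\subsection{Attaching patterns}

\subsubsection{Cavities}

If we erase the part of a polygon inside a ball, loose ends are left on the bounding sphere. We will move them inward one sphere at a time, joining them in pairs as we go. Each sphere is smaller than the last, so some joins are forced, and a forced join between mates would split off a cycle. The first lemma arranges that a join is only ever made by an end that has two options.

For $v\in S_R$, call its neighbours in $S_{R-1}$ its \emph{inner neighbours}. Fix a prime $p\ge d$, and put $R_0=2pd^4$.

\begin{lemma}\label{lem:hall}
For $R\ge R_0$ there is a set $Y\subset S_R$ such that:
\begin{enumerate}
\item each site of $Y$ can be given two inner neighbours, with no site given twice;
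\item the sites of $S_R\setminus Y$ can be matched to distinct inner neighbours.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ consist of those $v\in S_R$ that have at least two coordinates of absolute value at least $2$ and satisfy
\[
\sum_{i=1}^d i\,|v_i|\equiv0\pmod p.
\]
Give $v\in Y$ the inner neighbours obtained by reducing each of two such coordinates in absolute value. Suppose $u$ is given to $v$ through coordinate $i$ and to $v'$ through coordinate $j$. The congruence forces $i=j$. Since $u_i\ne0$, it follows that $v=v'$. This proves (1).

For (2) we check Hall's condition. Put $a=\lfloor R/(2d)\rfloor$, so that $a\ge p+1$, and put
\[
\sigma(v)=\sum_i(|v_i|-a)_+.
\]
Then $\sigma\ge R/2$ on $S_R$ and $\sigma+1\ge R/2$ on $S_{R-1}$. Let each $v\in S_R$ send mass $(|v_i|-a)_+/\sigma(v)$ to the inner neighbour obtained by reducing $|v_i|$. It sends total mass $1$, of which at least $1/d$ goes along a coordinate of largest absolute value.

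If $u\in S_{R-1}$ has $k$ coordinates of absolute value at least $a$, then it receives total mass
\[
\frac{\sigma(u)+k}{\sigma(u)+1}.
\]
Call $u$ \emph{congested} if $k\ge2$. Congested sites receive at most $1+2d/R$, and all others receive at most $1$.

Let $X\subset S_R\setminus Y$, and let $X'$ be the set of inner neighbours of sites of $X$. Call $u\in X'$ \emph{slack} if it receives mass at least $1/d$ from outside $X$. We claim that each congested $u\in X'$ has a slack site nearby.

Choose $i$ with $|u_i|$ largest, and $j\ne i$ with $|u_j|\ge a$. After reflecting coordinates we may assume $u_i,u_j>0$. For $0\le s<p$ put
\[
u^s=u+s(e_i-e_j)\in S_{R-1},\qquad v^s=u^s+e_i\in S_R.
\]
Coordinates $i$ and $j$ of $v^s$ are at least $2$, and the sum defining $Y$ changes by $i-j$ each time $s$ increases. So some $v^s$ lies in $Y$. Let $s$ be least with $v^s\notin X$. Then $u^s\in X'$, since either $s=0$ or $u^s$ is an inner neighbour of $v^{s-1}\in X$. Also $v^s$ sends at least $1/d$ to $u^s$. Thus $u^s$ is slack.

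The site $u$ is determined by $u^s$ and the triple $(i,j,s)$. Hence, if $X'$ has $b$ slack sites, it has at most $pd^2b$ congested sites. Counting the mass sent by $X$ gives
\[
|X|\le|X'|+\frac{2d}{R}\,pd^2b-\frac bd\le|X'|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:push}
Let $R\ge R_0$, and let $F$ be a path system with no vertex in $B_{R-1}$. One can join each end of $F$ on $S_R$ to one of its inner neighbours so that the result is a path system.
\end{lemma}

\begin{proof}
First extend the ends in $S_R\setminus Y$ along the matching of Lemma~\ref{lem:hall}. They arrive at distinct unused sites. Then treat the ends in $Y$ one at a time. When we come to $v$, each of the two sites given to $v$ has degree at most one, since it can only have received a matching edge. At most one of them is the current mate of $v$. Join $v$ to one that is not.
\end{proof}

We call this operation a \emph{push}. For large $R$ define
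\[
r(R)=R-2\bigl\lceil16d^2\log(2R+1)\bigr\rceil,
\]
and fix $R_1$ so that $r(R)\ge R_0+5$ whenever $R\ge R_1$.

\begin{lemma}\label{lem:cavity}
Let $R\ge R_1$ and $r=r(R)$. Let $F$ be a path system with no vertex in $B_{R-1}$. By adding lattice edges inside $B_R\setminus B_{r-1}$, one can extend $F$ to a path system that has at most two ends in $B_R$, all of them on $S_r$.
\end{lemma}

\begin{proof}
We describe one round, which moves the ends from $S_R$ to $S_{R-2}$. Suppose that there are $t$ ends on $S_R$. Push twice. If these pushes join $j$ pairs of ends, then $t'=t-2j$ ends arrive on $S_{R-2}$. Each of them, together with its neighbour in the path system, is a \emph{wire}. The wires are disjoint edges of the shell $A=S_{R-1}\cup S_{R-2}$. Call the other vertices of the path system in $A$ \emph{dead}. A join in the first push produces one dead vertex, and a join in the second produces three. So there are at most $3j$ dead vertices.

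In the lattice graph on $A$, contract each wire to a marked node. The result is connected and has maximum degree at most $4d$. Take a rooted spanning tree. Repeatedly cut off a minimal descendant subtree containing at least three marked nodes. Each such subtree has at most $8d+1$ marked nodes, and at most two marked nodes are left at the end. Let $g$ be the number of these subtrees that contain no dead vertex. Then
\begin{equation}\label{eq:groups}
t'-2\le(8d+1)(g+3j).
\end{equation}

Treat these $g$ subtrees one at a time. In each, choose two marked nodes whose ends are not currently mates, at least possible distance in the subtree. No marked node lies between them, since its end could be the mate of at most one of theirs. We therefore have a lattice path in $A$ from one wire to the other whose interior sites are unused. If this path meets a wire at its vertex on $S_{R-1}$, delete the other vertex of that wire. Now add the path. This removes two ends and creates no cycle.

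After the round, all ends in $B_R$ lie on $S_{R-2}$, and there are $t^*=t-2(j+g)$ of them. By \eqref{eq:groups},
\[
t-2\le(24d+5)(j+g)\le15d\,(t-t^*).
\]
So the excess of the number of ends over two shrinks by a factor of at least $1-1/(15d)$ per round. Initially $t\le(2R+1)^d$. After $(R-r)/2$ rounds the excess is less than one.
\end{proof}

\subsubsection{Attachment}

Once a cavity is open, we can put a pattern in it. We can also choose how much of it to fill.

\begin{proposition}\label{prop:attach}
Fix a pattern $P$ and $0<\eta<1/2$. The following holds for all sufficiently large $R$. Let $\pi$ be a polygon with a vertex in $B_{R-1}(x)$ and a vertex outside $B_R(x)$. Let $m$ have the same parity as the number of vertices of $\pi$ in $B_R(x)$, and suppose that
\[
\eta|B_R|\le m\le(1-\eta)|B_R|.
\]
Then some polygon agrees with $\pi$ outside $B_R(x)$, has exactly $m$ vertices in $B_R(x)$, and has an occurrence of $P$ at $x$. The same is true for walks whose two ends lie outside $B_R(x)$.
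\end{proposition}

\begin{proof}
Translate so that $x=0$. In the case of a walk, join its ends by a jump, to be removed at the end of the proof. Delete the vertices in $B_{R-1}$, and then any vertices that have become isolated. This leaves a nonempty path system with all its ends on $S_R$. Lemma~\ref{lem:cavity} extends it to a single path, whose ends $u,v$ lie on $S_r$.

Put $s=r-5$. We first lead $u$ and $v$ to $\pm se_1$. Consider the lattice graph on
\[
\{u,v\}\cup(B_{r-1}\setminus B_s)\cup\{se_1,-se_1\}.
\]
It contains the two disjoint shells $S_{r-1}\cup S_{r-2}$ and $S_{r-3}\cup S_{r-4}$. Four pushes give paths from $u$ and from $v$ that meet both shells. These paths are disjoint because $u$ and $v$ are mates. The first coordinate axis gives disjoint paths from $se_1$ and from $-se_1$ that meet both shells. Deleting any one vertex leaves intact one shell and one path of each pair. By Menger's theorem, the graph contains two disjoint paths from $\{u,v\}$ to $\{se_1,-se_1\}$. Add them.

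It remains to join $-se_1$ to $se_1$ inside $B_s$. For large $R$ the cube $Q$ of the pattern lies in $B_s$. Begin with the path that follows the axis to $-qe_1$, then follows $P$, and then follows the axis again. The resulting polygon has $O(R^{d-1}\log R)$ vertices in $B_R$, where implied constants may depend on $P$.

We lengthen the two subpaths on which $|x_1|\ge q+1$. To \emph{extrude} an edge $yz$ in direction $e$ is to replace it by the path $y,\,y+e,\,z+e,\,z$, and then to repeat this with the new middle edge for as long as the path stays in $B_s$. For $i=2,\dots,d$ in turn, colour the edges of each subpath alternately red and blue. Extrude the red edges in direction $e_i$ and the blue edges in direction $-e_i$. At the start of this stage the subpaths lie in the span of $e_1,\dots,e_{i-1}$, and edges of one colour are disjoint. So the path remains self-avoiding. No new vertex lies in $Q$.

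After stage $i$, the subpaths cover every site $y$ in the span of $e_1,\dots,e_i$ with $|y_1|\ge q+2$ and $|y|\le s-i$. Indeed, by induction the projection of $y$ to the span of $e_1,\dots,e_{i-1}$ is an interior vertex of a subpath. It therefore lies on an edge of each colour, and the extrusion of one of these edges reaches $y$. So the final polygon misses only $O(R^{d-1}\log R)$ sites of $B_R$.

Each replacement adds two vertices. All the polygons obtained have the same parity of size as $\pi$, because the lattice is bipartite, and the same is true for walks. Since $|B_R|$ has order $R^d$, one of them has exactly $m$ vertices in $B_R$.
\end{proof}

\subsubsection{Counting attachments}

We can now run the counting argument of \cite{BGR,Cha}.

\begin{proposition}\label{prop:count}
For each pattern $P$ there are constants $R$ and $C_0$ with the following property. Let $\Lambda$ be a finite set of sites and let $1\le j\le n/C_0$ be an integer. Let $\mathscr H$ be a set of polygons of size $n$ in $\Lambda$. Suppose that each has at most $j$ occurrences of $P$, and at least $n/2$ vertices $x$ with $B_R(x)\subset\Lambda$. Then the weight of $\mathscr H$ is at most
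\[
\Bigl(\frac{C_0j}{n}\Bigr)^{j}\sum_{|n'-n|\le C_0j}Z_{n'}(\Lambda).
\]
The walks of size $n$ with at most $j$ occurrences of $P$ satisfy the same bound, with $W_{n'}$ in place of $Z_{n'}(\Lambda)$.
\end{proposition}

\begin{proof}
Take $R$ from Proposition~\ref{prop:attach} with $\eta=1/4$. Implied constants here may depend on $P$. For each $\pi\in\mathscr H$, greedily choose $M\ge n/(2|B_{2R}|)$ vertices whose balls of radius $R$ are disjoint and lie in $\Lambda$. If $C_0\ge4|B_{2R}|$, then $M\ge2j$. For each set $J$ of $j$ chosen vertices, attach $P$ at the members of $J$ in turn. An attachment changes nothing in the other balls, so Proposition~\ref{prop:attach} applies each time. The number of sets $J$ is at least $(n/(2|B_{2R}|j))^j$.

The resulting polygon $\pi'$ lies in $\Lambda$. By \eqref{eq:local}, its size and energy differ from those of $\pi$ by $O(j)$. The cube of any new occurrence of $P$ meets one of the $j$ balls, so $\pi'$ has $O(j)$ occurrences in all. The set $J$ is a subset of their centres. Hence $\pi'$ leaves $e^{O(j)}$ choices for $J$, and then $e^{O(j)}$ choices for $\pi$ by \eqref{eq:local}. Summing weights over the pairs $(\pi,J)$ gives the bound.

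For walks, use only balls that miss both ends. At least $n-2|B_R|\ge n/2$ vertices are centres of such balls, and the argument is otherwise the same.
\end{proof}

\subsection{Smooth growth}

To use Proposition~\ref{prop:count}, we must know that changing the size by $O(j)$ changes the total weight by a factor of at most $e^{O(j)+o(n)}$. Concatenating two walks end to end does not work directly, because their ends may be buried. Instead we let the walks overlap a little, and then remove the intersections.

\subsubsection{Removing intersections}

\begin{lemma}\label{lem:repair}
Let $\Omega$ be a cyclic sequence of at least three sites, with consecutive terms adjacent, viewed also as a lattice subgraph. Let $D$ be a finite nonempty set containing every site that $\Omega$ visits more than once. There is a set $A\supset D$, with $|A|\le C|D|$ and lying within distance $C$ of the smallest box containing $D$, with the following property. If $\Omega$ visits a site outside $A$, then some polygon agrees with $\Omega$ outside $A$.
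\end{lemma}

\begin{proof}
Put $R=R_1$ and $r=r(R)$. Let $U$ consist of $D$ and its neighbours. While two components of $U$ are within distance $2R$, add a shortest lattice path between them. Each addition uses fewer than $2R$ sites and lowers the number of components, so in the end $|U|\le C|D|$. Let $A$ be the set of sites within distance $R$ of $U$. The $R$-neighbourhoods of different components of $U$ are disjoint.

Keep one visit of $\Omega$ to each of its sites, and replace each run of discarded visits by a jump. This gives a cycle $\Gamma$ on distinct sites that agrees with $\Omega$ outside $U$. Each jump has both endpoints in one component of $U$, and we say that it \emph{belongs} to that component. All later changes take place inside $A$. A vertex outside $A$ therefore keeps its two distinct neighbours, so $\Gamma$ never degenerates.

We remove the jumps of one component $T$ at a time. Order its sites as $x_1,\dots,x_k$ so that each except the last is adjacent to a later one. This can be done by stripping leaves from a spanning tree. Before step $i$ we will have the following invariant:
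\begin{quote}
every endpoint of a jump belonging to $T$ lies in $B_r(x_i)\cup\dots\cup B_r(x_k)$.
\end{quote}
It holds for $i=1$.

At step $i<k$, let $x$ be a later neighbour of $x_i$. Then $B_r(x_i)\subset B_{R-1}(x)$. If $\Gamma$ misses $B_{R-1}(x)$, there is nothing to do. Otherwise delete the vertices in this ball, and then any isolated vertices. We obtain a path system. Each of its ends either lies on $S_R(x)$ or was an endpoint of a jump belonging to $T$. Apply Lemma~\ref{lem:cavity} about $x$. Then join the resulting paths into a single cycle by new jumps, and declare that these belong to $T$. Every endpoint of a jump belonging to $T$ is now either on $S_r(x)$ or an old endpoint outside $B_r(x_i)$. So the invariant holds for $i+1$.

At step $k$, all jumps belonging to $T$ lie in $B_r(x_k)$. If there are any, delete the vertices in $B_{R-1}(x_k)$, and then any isolated vertices. All ends are now on $S_R(x_k)$. Lemma~\ref{lem:cavity} gives a single path with both ends on $S_r(x_k)$. Close it with a lattice path through the empty ball $B_{r-1}(x_k)$.

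These steps stay within distance $R$ of $T$, so they do not affect the jumps of other components. When all components have been treated, $\Gamma$ is a polygon.
\end{proof}

\subsubsection{Free and dilute polymers}

We now sew many short walks into one long polygon. Pairing walks that have the same displacement is an idea of Hammersley \cite{Ham}. Chains of small polygons were used to fill a domain by Duminil-Copin, Kozma and Yadin \cite{DKY}. Here the pieces are placed at random and are allowed to collide.

\begin{proposition}\label{prop:sew}
Let $m$ be sufficiently large, and put $\rho=\lceil m^{2/(d+1)}\rceil$. There is a constant $a_m$ such that, for all sufficiently large even $n$ and all $L\ge a_mn^{1/d}$,
\[
\frac1n\log Z_n(\Lambda_L)\ge\frac1m\log W_m-C\,\frac{\rho\log m}{m}.
\]
\end{proposition}

\begin{proof}
Choose $z$ so that the walks of size $m$ ending at $z$ have total weight $w\ge W_m/(2m)^d$. Let $k$ be a large integer, to be specified in terms of $n$.

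\emph{Placing the pieces.} Take $k$ disjoint lattice cubes of side $\rho$, each adjacent to the next, inside a cube of side $\rho\lceil k^{1/d}\rceil$. Choose $y_{2i-1}$ and $y_{2i}$ uniformly in the $i$th cube. Choose walks $\omega_1,\dots,\omega_{2k}$ of size $m$ ending at $z$, with probability proportional to weight. Make all these choices independently, and call $y_i+\omega_i$ the $i$th \emph{piece}.

Any given site $x$ lies on an expected number of pieces at most
\[
\frac{2}{\rho^d}\sum_{y\in\Z^d}\mathbb P(x-y\in\omega_1)=\frac{2m}{\rho^d}.
\]
An \emph{incidence} is a pair $(i,x)$ with $x$ on piece $i$. It is \emph{close} if $x$ is within distance $\ell$ of another piece. Let $X$ be the number of close incidences. By independence,
\[
\mathbb EX\le2km\,|B_\ell|\,\frac{2m}{\rho^d}\le Ck\rho.
\]
By Markov's inequality we can fix the $y_i$ so that the tuples $(\omega_1,\dots,\omega_{2k})$ with $X\le Ck\rho$ have total product weight at least $w^{2k}/2$. Call these tuples \emph{good}.

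\emph{Sewing.} Given a good tuple, traverse piece $1$ forwards, piece $2$ backwards, piece $3$ forwards, and so on. Connect consecutive pieces, and the last piece to the first, by shortest lattice paths. All pieces have displacement $z$, so these connectors have total length at most $Ck\rho$. Call the resulting cyclic sequence $\Omega$. Let $D$ consist of the sites of the connectors and of the close incidences, and take $A$ from Lemma~\ref{lem:repair}. Then $|A|\le Ck\rho$.

Any set $A'$ of sites carries at most $|A'|+X$ incidences. For large $m$ we have $|A|+X<2km$, so $\Omega$ leaves $A$, and the lemma gives a polygon $\pi$. Consider a site $x$ at distance more than $\ell$ from $A$. It lies on $\pi$ exactly when it lies on a piece. In that case the piece is unique, and it coincides with $\pi$ on $B_\ell(x)$. Therefore, for a constant $C_1\ge1$ independent of $m$ and $k$,
\begin{equation}\label{eq:sewn}
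\bigl||\pi|-2km\bigr|\le C_1k\rho,\qquad\Bigl|H(\pi)-\sum_iH(\omega_i)\Bigr|\le C_1k\rho.
\end{equation}

\emph{Recovering the pieces.} Call a step of a piece \emph{special} if it is the first step, or if it or its predecessor is not an edge of $\pi$. There are at most $Ck\rho$ special steps. Every other step is determined by $\pi$ and the preceding step. So the tuple is determined by $\pi$ together with the times and directions of its special steps. There are fewer than $2km$ steps in all, so the number of tuples giving $\pi$ is at most
\[
\sum_{b\le Ck\rho}\binom{2km}{b}(2d)^b\le e^{Ck\rho\log m}.
\]
With \eqref{eq:sewn}, this shows that the polygons obtained have total weight at least $W_m^{2k}e^{-Ck\rho\log m}$.

\emph{Correcting the size.} Given a large even $n$, take $k=\lfloor n/(2m+2C_1\rho)\rfloor$. By \eqref{eq:sewn},
\[
C_1k\rho\le n-|\pi|\le4C_1k\rho.
\]
Choose $R$ with $8C_1k\rho\le|B_R|\le9C_1k\rho$. Let $v$ be a vertex of $\pi$ with largest first coordinate, and put $x=v+(R-1)e_1$. Then $v\in B_{R-1}(x)$, and $B_R(x)$ contains at most $2d$ vertices of $\pi$. Apply Proposition~\ref{prop:attach} in this ball, with $\eta=1/10$ and any fixed pattern, to bring the size to exactly $n$.

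All the resulting polygons lie in one fixed cube of side at most $a_mn^{1/d}$, for a suitable $a_m$. There are thus at most $a_m^dn$ possible centres $x$. By \eqref{eq:local}, the correction loses a factor of at most $a_m^dne^{Ck\rho}$ in total weight. For large $n$ we conclude that
\[
\log Z_n(\Lambda_L)\ge2k\log W_m-Ck\rho\log m.
\]
The proposition follows, since $k\le n/m$, $|n-2km|\le Ck\rho$, and $|\log W_m|\le Cm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
We have $Z_n\ge L^{-d}Z_n(\Lambda_L)$. Take $L=\lceil a_mn^{1/d}\rceil$ in Proposition~\ref{prop:sew}. For every large $m$ this gives
\begin{equation}\label{eq:liminf}
\liminf_{n\text{ even}}\frac1n\log Z_n\ge\frac1m\log W_m-Cm^{2/(d+1)-1}\log m.
\end{equation}
As $d\ge2$, the error tends to zero. So the lower limit for polygons is at least the upper limit for walks.

Conversely, deleting an edge or a vertex from a polygon and translating gives a walk. At most two translation classes of polygons give the same walk. Hence $W_n$ and $W_{n-1}$ are both at least $Z_n/C$ for even $n$. It follows that the upper and lower limits for walks and for polygons all coincide. Their common value $f$ is finite because $|\log W_n|\le Cn$. The bound on $W_n$ is now \eqref{eq:liminf}, after increasing $C$ to cover small sizes.
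\end{proof}

\subsubsection{Dense polymers}

At positive density we can change the size directly, by refilling one large cavity.

\begin{proposition}\label{prop:dense}
For each $0<\varepsilon\le1/2$ there is a constant $C_\varepsilon$ with the following property. Let $n$ and $n'$ be even, and suppose that
\[
\varepsilon L^d\le n\le(1-\varepsilon)L^d,\qquad|n'-n|\le\Delta,\qquad C_\varepsilon\le\Delta\le L^d/C_\varepsilon.
\]
Then $Z_{n'}(\Lambda_L)\le L^de^{C_\varepsilon\Delta}Z_n(\Lambda_L)$.
\end{proposition}

\begin{proof}
Let $R$ be least with $V=|B_R|\ge10\Delta/\varepsilon$. Then $V\le C\Delta/\varepsilon$. By taking $C_\varepsilon$ large, we make $R$ as large and $R/L$ as small as we need. In particular we may assume that $|S_R|\le\varepsilon V/10$, that $V<n'$, and that
\[
\Delta+4dRL^{d-1}\le\varepsilon L^d/2.
\]

Let $\pi$ be a polygon of size $n'$ in $\Lambda_L$, and consider the balls of radius $R$ contained in $\Lambda_L$. There are at most $L^d$ of them. All but at most $4dRL^{d-1}$ sites of $\Lambda_L$ lie in exactly $V$ of them. By averaging, one ball has at least $\varepsilon V/2$ sites on $\pi$, and one has at least $\varepsilon V/2$ sites off $\pi$.

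Move the centre from the former to the latter by unit steps, keeping the ball in $\Lambda_L$. Each step changes the number of vertices of $\pi$ in the ball by at most $|S_R|$. So the first ball in which this number is at most $(1-\varepsilon/2)V$ still has at least $\varepsilon V/2$ vertices of $\pi$. Call this ball $B_R(x)$.

The polygon meets $B_{R-1}(x)$ because $|S_R|<\varepsilon V/2$, and it leaves $B_R(x)$ because $V<n'$. Since $|n-n'|\le\varepsilon V/10$, Proposition~\ref{prop:attach} with $\eta=\varepsilon/3$ changes $\pi$ inside this ball into a polygon of size $n$. There are at most $L^d$ choices of $x$, and \eqref{eq:local} gives the result.
\end{proof}

\section{Applications to the lattice ensembles}

\subsection{The Pattern Theorem for walks and free polygons}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}, cases (1) and (2)]
Take $R$ and $C_0$ from Proposition~\ref{prop:count}. Choose $c>0$ with $C_0c\,e^{C_0|f|}\le e^{-4}$, and put $j=\lfloor cn\rfloor$. Represent each free polygon by a translate through the origin, and let $\Lambda=B_{n+R}$. Then $Z_{n'}(\Lambda)\le|\Lambda|Z_{n'}$.

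By Theorem~\ref{thm:free}, both $Z_{n'}$ and $W_{n'}$ are at most $e^{fn+C_0|f|j+o(n)}$ when $|n'-n|\le C_0j$. So, by Proposition~\ref{prop:count}, the walks or free polygons with at most $cn$ occurrences of $P$ have total weight at most
\begin{equation}\label{eq:poor}
e^{fn-4j+o(n)}\le e^{(f-3c)n}
\end{equation}
for large $n$. The whole ensemble has weight $e^{fn+o(n)}$, so the probability in question is at most $e^{-2cn}$.
\end{proof}

\subsection{The Pattern Theorem for confined polygons}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}, case (3)]
Keep the constant $c$ from the preceding proof. By Theorem~\ref{thm:free} and Proposition~\ref{prop:sew}, there is a constant $a$ such that
\[
Z_n(\Lambda_L)\ge e^{(f-c)n}
\]
whenever $n$ is large and even and $L\ge an^{1/d}$. There are three ranges of $L$ to consider.

If $L>2n$, each translation class has between $(L/2)^d$ and $L^d$ representatives in $\Lambda_L$. The probability is then at most $2^d$ times that for free polygons, and so at most $e^{-cn}$ for large $n$.

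If $an^{1/d}\le L\le2n$, then \eqref{eq:poor} bounds the probability by $L^de^{-2cn}$. Again this is at most $e^{-cn}$ for large $n$.

Finally, suppose that $L<an^{1/d}$. After decreasing $\varepsilon$ we have $\varepsilon\le1/2$ and $\varepsilon L^d\le n\le(1-\varepsilon)L^d$. At most $2dRL^{d-1}$ sites $x\in\Lambda_L$ have $B_R(x)\not\subset\Lambda_L$, and this is less than $n/2$ for large $n$. Put $j=\lfloor c'n\rfloor$, where $c'>0$ is small. Apply Proposition~\ref{prop:count}, and then Proposition~\ref{prop:dense} with $\Delta=C_0j$. The probability of at most $c'n$ occurrences is at most
\[
(2C_0j+1)\,L^d\,\bigl(C_0c'e^{C_\varepsilon C_0}\bigr)^j.
\]
Choose $c'$ so that the last bracket is at most $e^{-2}$. Since $L^d\le n/\varepsilon$, the bound is at most $e^{-c'n}$ for large $n$. The smaller of $c$ and $c'$ works in every case.
\end{proof}

\subsection{Knotting}

\begin{proof}[Proof of Theorem~\ref{thm:knot}]
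As in \cite{SSW,SW}, choose a pattern $P$ that meets the boundary of its solid cube only at its two ends, and that forms with the cube a knotted ball pair of type $K$. A sufficiently fine lattice approximation of a knotted arc provides one.

By Theorem~\ref{thm:pattern}, with probability at least $1-e^{-cn}$ the pattern occurs more than $cn$ times. The cube of an occurrence meets at most $(4q+1)^3$ such cubes, counting itself. So at least $cn/(4q+1)^3$ of the cubes are pairwise disjoint. Each of these solid cubes meets the polygon in exactly its copy of $P$, and therefore splits off a connect summand of type $K$. The polygon is knotted because genus is additive. Decreasing $c$ completes the proof.
\end{proof}

\section{Conclusion}

The attachment method for knot diagrams applies to lattice polygons once one can open a cavity near any vertex. That surgery is deterministic and local, so it works for every finite-range interaction and inside a container. It gives knotting in collapsed and confined ensembles. It also shows that walks and polygons have the same free energy. In particular, for the contact energy, any non-analyticity in $\beta$ occurs at the same point for both. We have not proved that such a collapse transition exists.

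Our results do not cover packing fraction exactly one, that is, Hamiltonian cycles of the cube. The surgery may leave vacant sites near the wall of the cavity, and Proposition~\ref{prop:dense} needs a positive density of vacancies to compensate for them. Simulations indicate that unknots are exponentially rare in that case as well \cite{LBG}. A proof along the present lines would need a version of Lemma~\ref{lem:cavity} that leaves no site of the wall unused.

\begin{thebibliography}{99}

\bibitem{BGR} E.~A. Bender, Z.-C. Gao and L.~B. Richmond, Submaps of maps. I. General 0--1 laws, \emph{J. Combin. Theory Ser. B} 55 (1992), 104--117.

\bibitem{Cha} H.~Chapman, Asymptotic laws for random knot diagrams, arXiv:1608.02638 (2016).

\bibitem{Del} M.~Delbr\"uck, Knotting problems in biology, \emph{Proc. Sympos. Appl. Math.} 14 (1962), 55--63.

\bibitem{DKY} H.~Duminil-Copin, G.~Kozma and A.~Yadin, Supercritical self-avoiding walks are space-filling, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 50 (2014), 315--326.

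\bibitem{FW} H.~L. Frisch and E.~Wasserman, Chemical topology, \emph{J. Amer. Chem. Soc.} 83 (1961), 3789--3795.

\bibitem{Ham} J.~M. Hammersley, The number of polygons on a lattice, \emph{Proc. Cambridge Philos. Soc.} 57 (1961), 516--523.

\bibitem{HW} J.~M. Hammersley and D.~J.~A. Welsh, Further results on the rate of convergence to the connective constant of the hypercubical lattice, \emph{Quart. J. Math. Oxford} 13 (1962), 108--110.

\bibitem{HH} A.~Hammond and T.~Helmuth, Self-attracting self-avoiding walk, \emph{Probab. Theory Related Fields} 175 (2019), 677--719.

\bibitem{dH} F.~den Hollander, \emph{Random Polymers}, Lecture Notes in Math. 1974, Springer, 2009.

\bibitem{JvR} E.~J. Janse van Rensburg, \emph{The Statistical Mechanics of Interacting Walks, Polygons, Animals and Vesicles}, 2nd ed., Oxford University Press, 2015.

\bibitem{JOT} E.~J. Janse van Rensburg, E.~Orlandini and M.~C. Tesi, Thermodynamics of confined knotted lattice polygons, arXiv:2603.07730 (2026).

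\bibitem{Kes} H.~Kesten, On the number of self-avoiding walks, \emph{J. Math. Phys.} 4 (1963), 960--969.

\bibitem{LBG} R.~Lua, A.~L. Borovinskiy and A.~Yu. Grosberg, Fractal and statistical properties of large compact polymers: a computational study, \emph{Polymer} 45 (2004), 717--731.

\bibitem{Mad} N.~Madras, A pattern theorem for lattice clusters, \emph{Ann. Comb.} 3 (1999), 357--384.

\bibitem{OW} E.~Orlandini and S.~G. Whittington, Statistical topology of closed curves: some applications in polymer physics, \emph{Rev. Mod. Phys.} 79 (2007), 611--642.

\bibitem{PT} N.~P\'etr\'elis and N.~Torri, Collapse transition of the interacting prudent walk, \emph{Ann. Inst. Henri Poincar\'e D} 5 (2018), 387--435.

\bibitem{Pip} N.~Pippenger, Knots in random walks, \emph{Discrete Appl. Math.} 25 (1989), 273--278.

\bibitem{Sot} C.~E. Soteros, Knots in graphs in subsets of $\Z^3$, in \emph{Topology and Geometry in Polymer Science}, IMA Vol. Math. Appl. 103, Springer, 1998, 101--133.

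\bibitem{SSW} C.~E. Soteros, D.~W. Sumners and S.~G. Whittington, Entanglement complexity of graphs in $\Z^3$, \emph{Math. Proc. Cambridge Philos. Soc.} 111 (1992), 75--91.

\bibitem{SW} D.~W. Sumners and S.~G. Whittington, Knots in self-avoiding walks, \emph{J. Phys. A} 21 (1988), 1689--1694.

\bibitem{TJOW94} M.~C. Tesi, E.~J. Janse van Rensburg, E.~Orlandini and S.~G. Whittington, Knot probability for lattice polygons in confined geometries, \emph{J. Phys. A} 27 (1994), 347--360.

\bibitem{TJOW96} M.~C. Tesi, E.~J. Janse van Rensburg, E.~Orlandini and S.~G. Whittington, Interacting self-avoiding walks and polygons in three dimensions, \emph{J. Phys. A} 29 (1996), 2451--2463.

\bibitem{Uel} D.~Ueltschi, A self-avoiding walk with attractive interactions, \emph{Probab. Theory Related Fields} 124 (2002), 189--203.

\end{thebibliography}

\end{document}
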